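\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Smooth homeomorphisms and PL structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{smooth homeomorphism} is a homeomorphism of class $C^\infty$, whose inverse need not be differentiable. Scharlemann and Siebenmann proved that in dimension at least five such a map is isotopic to a PL homeomorphism. Kirby and Scharlemann conjectured that the manifolds modelled on the pseudogroup generated by smooth homeomorphisms are classified in the same way as PL manifolds. We disprove this conjecture in every dimension $n\geq 5$. In particular, every closed topological $5$-manifold has an atlas of this kind, and all smoothings of the $5$-torus are isomorphic in this category. The main tool is flattening along a hyperplane, carried out in several transverse directions.
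\end{abstract}

\maketitle

\section{Introduction}

We begin with the terminology needed for our results, which are Theorem \ref{main} and Corollary \ref{cor}. All manifolds are metrizable and have no boundary.

A \emph{smooth homeomorphism} is a homeomorphism of class $C^\infty$. Let $\Sm_n$ be the pseudogroup generated by the smooth homeomorphisms between open subsets of $\R^n$. Thus a homeomorphism belongs to $\Sm_n$ if, near each point, it is a finite composition of smooth homeomorphisms and their inverses. An \emph{$\Sm$-structure} on a topological $n$-manifold is a maximal atlas with transition maps in $\Sm_n$. An \emph{$\Sm$-isomorphism} is a homeomorphism whose expressions in charts belong to $\Sm_n$. Every smooth manifold is an $\Sm$-manifold.

The basic example of a smooth homeomorphism is the map $t\mapsto te^{-1/t^2}$, which is flat at the origin. Composition with flat maps can remove singularities. In this way one obtains a smooth homeomorphism from any twisted sphere to the standard sphere, and one sees that PL homeomorphisms belong to $\Sm_n$; see Scharlemann and Siebenmann \cite{SS1,SS2}. In the other direction, these authors proved that a smooth homeomorphism in dimension $n\geq5$ is isotopic to a PL homeomorphism of Whitehead triangulations. The introduction of \cite{SS2}, where $\Sm_n$ is called $\mathrm{MCCG}_n$, records the following conjecture and attributes it to Kirby and Scharlemann \cite{KSch}.

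\begin{conjecture}
The classification of $n$-dimensional $\Sm$-manifolds up to isomorphism coincides naturally with that of PL $n$-manifolds.
\end{conjecture}

We are not aware of later progress on this conjecture. Our main result shows that $\Sm$-structures do not detect the Kirby--Siebenmann classes, whose definition is recalled in Section \ref{facts}.

\begin{theorem}\label{main}
\begin{enumerate}
\item Every closed topological $5$-manifold carries an $\Sm$-structure.
\item Let $f:M'\to M$ be a homeomorphism of closed smooth $5$-manifolds. Suppose that its class $\kappa(f)\in H^3(M;\Z/2)$ is dual to a union of disjoint embedded $2$-tori with trivial normal bundles. Then $f$ is isotopic to an $\Sm$-isomorphism. The hypothesis always holds when $M=T^5$.
\end{enumerate}
\end{theorem}

The analogous statements for Lipschitz structures are due to Sullivan \cite{Su}, and they do not imply this theorem. Indeed, by Sard's theorem every element of $\Sm_n$ is a diffeomorphism on an open dense set, whereas a bi-Lipschitz map may be nowhere smooth.

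A natural correspondence as in the conjecture would preserve the underlying topological manifold and would send a smooth manifold to its Whitehead triangulation. Each of these requirements fails.

\begin{corollary}\label{cor}
The conjecture is false for every $n\geq5$. More precisely, in each such dimension there are
\begin{enumerate}
\item a closed $\Sm$-manifold that is not homeomorphic to any PL manifold;
\item a closed smooth manifold that is $\Sm$-isomorphic to $T^n$ but not PL homeomorphic to $T^n$.
\end{enumerate}
\end{corollary}

By the theorem of Scharlemann and Siebenmann, the isomorphism in (2) is a composition of smooth homeomorphisms and their inverses only locally. We obtain no result in dimension four. We also leave open whether (1) of Theorem \ref{main} holds in all higher dimensions, and whether the hypothesis in (2) can be dropped.

Our starting point is Alexandrino's construction \cite[Section 3]{Al} of a smooth homeomorphism of a Coxeter chamber that makes the quotient map of a polar foliation smooth. There, a map whose derivatives grow like negative powers of the distance to a stratum is composed with a contraction that is flat in the normal direction. We apply this device to a homeomorphism with nonzero Kirby--Siebenmann class, of the self-similar kind introduced by Siebenmann \cite{Si}. The new point is that such a homeomorphism can be broken, locally, into factors to which the device applies.

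Section \ref{facts} collects what we need from smoothing theory. Section \ref{maps} proves the factorization result, Theorem \ref{wedge}. Section \ref{proofs} combines the two and proves Theorem \ref{main} and Corollary \ref{cor}.

\section{Facts about smoothings of topological manifolds}\label{facts}

The results of this section are due to Kirby and Siebenmann \cite[Essay I, Theorem 4.1; Essay IV, Theorem 10.1; Essay V, \S5]{KS}. From now on, homology and (\v Cech) cohomology have coefficients in $\Z/2$.

A topological manifold $X$ of dimension at least five has a class $\ks(X)\in H^4(X)$, which vanishes if and only if $X$ has a PL structure. Once a reference PL structure is fixed, any PL structure $\Theta$ has a class $\kappa(\Theta)\in H^3(X)$. This class is an isotopy invariant and vanishes for the reference structure. Both classes are natural under restriction to open sets, pull-back by coverings, and products with PL manifolds.

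The class of a smooth structure is that of its Whitehead triangulation. The class $\kappa(f)$ of a homeomorphism $f:M'\to M$ is the class of the structure transported from $M'$ to $M$. Since $\pi_i(\mathrm{TOP}/\mathrm{O})=0$ for $i\leq6$, $i\neq3$, these classes govern all of smoothing theory in dimension five.

\begin{theorem}\label{KS}
Let $X$ be a topological $5$-manifold with a distance function.
\begin{enumerate}
\item $X$ is smoothable if and only if $\ks(X)=0$.
\item Fix a smooth structure $\Theta_0$ on $X$ and a closed set $C\subset X$. A smooth structure $\Theta$ that equals $\Theta_0$ near $C$ has a relative class $\kappa(\Theta)\in H^3(X,C)$. This class is natural, it is invariant under isotopies fixed near $C$, and every element of $H^3(X,C)$ occurs.
\item Let $\Theta,\Theta'$ be two such structures with the same class, and let $\delta:X\to(0,\infty)$ be continuous. Then there is an isotopy from the identity to a diffeomorphism $(X,\Theta)\to(X,\Theta')$ that is fixed near $C$ and moves each point $p$ by less than $\delta(p)$.
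\end{enumerate}
\end{theorem}

We use three further results. The homeomorphism group of a closed manifold is locally contractible \cite{Ce,EK}. Closed topological $5$-manifolds have handle decompositions \cite[Theorem 9.1]{FQ}. Finally, there are closed $5$-manifolds with $\ks\neq0$, for instance the product of Freedman's $E_8$-manifold with a circle \cite{FQ}.

\section{Maps supported in a wedge}\label{maps}

Write the points of $\R^n$ as $p=(z,u,t)\in\R^{n-2}\times\R\times\R$. We call $t$ the \emph{height} of $p$ and put $U=\{t>0\}$. A family of diffeomorphisms of $U$ is \emph{bounded} if there are constants $C_m$ such that each member $f$, as well as its inverse, satisfies
\begin{equation}\label{bounded}
|d^m(f-\id)(p)|\leq C_m\,t^{1-m}\qquad(m\geq0,\ p\in U).
\end{equation}
The case $m=0$ shows that $p$ and $f(p)$ have comparable heights. It also shows that $f$ extends by the identity to a homeomorphism of $\R^n$, which we again denote by $f$. By the chain rule, the compositions of a fixed number of members of a bounded family form a bounded family.

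A homeomorphism of $\R^n$ is \emph{factorable} if it is a finite composition of smooth homeomorphisms of $\R^n$ and their inverses. Throughout, $\eps=10^{-4}$.

\begin{theorem}\label{wedge}
Let $H$ be a bounded diffeomorphism of $U$ with the following properties:
\begin{enumerate}
\item $H$ is the identity outside the wedge $\{|u|\leq\eps t\}$;
\item $|H^{\pm1}(p)-p|\leq\eps t$ for all $p\in U$.
\end{enumerate}
Then $H$ agrees with a factorable homeomorphism on a neighborhood of $\{u=t=0\}$. In particular $H\in\Sm_n$.
\end{theorem}

The last assertion follows from the first, because $H$ is a local diffeomorphism outside $\{u=t=0\}$.

\subsection{Motivation}

Suppose first that $H$ changes only the coordinate $t$. Then, as in \cite{Al}, a flat contraction of that coordinate absorbs the negative powers in \eqref{bounded}, and the composition is smooth. This does not help when the components of $H$ along the wall $\{t=0\}$ oscillate, because the contraction does not affect them.

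However, there are $n$ independent directions transverse to the wall. A map that is $C^1$-close to the identity is a product of $n$ maps, each of which moves points in just one of these directions, and each factor can be flattened in its own direction. It is therefore enough to join $H$ to the identity by an isotopy whose speed at height $t$ is $O(t)$.

Think of $H$ as a vertical strand at $u=0$. We would like to cancel it against a copy of $H^{-1}$ placed at $u=1$. Sliding one strand onto the other at the permitted speed takes time about $1/t$ at height $t$, which is too long. Instead we create about $1/t$ pairs of strands $H,H^{-1}$ at height $t$, and slide each strand a distance of about $t$. This is a variant of the infinite repetition trick, as used for example by Mather \cite{Ma}. The arrangement of the pairs resembles the Ponzi schemes of Block and Weinberger \cite{BW}.

\subsection{Proof of Theorem \ref{wedge}}

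We start with the flattening step.

\begin{lemma}\label{flatten}
A bounded diffeomorphism $f$ of $U$ with $|df-I|\leq\frac12$ is factorable.
\end{lemma}

\begin{proof}
Choose orthonormal coordinates $y_1,\dots,y_n$ with $t=(y_1+\dots+y_n)/\sqrt n$. Write $f=\id+(v_1,\dots,v_n)$ and set
\[
F_i=\id+(v_1,\dots,v_i,0,\dots,0),\qquad 0\leq i\leq n .
\]
The map $F_i-\id$ is $\frac12$-Lipschitz on $\R^n$ and vanishes on $\{t\leq0\}$. Hence $F_i$ is a homeomorphism of $\R^n$ that restricts to a diffeomorphism of $U$. It is bounded: $F_i$ inherits \eqref{bounded} from $f$, and the estimates for its inverse follow from $|F_i-\id|\leq t/2$ and $|(dF_i)^{-1}|\leq2$. Thus $f=f_n\cdots f_1$, where $f_i=F_iF_{i-1}^{-1}$ is bounded and changes only the coordinate $y_i$.

Fix $i$ and put $y'=(y_j)_{j\neq i}$. Since $\partial t/\partial y_i\neq0$, the pair $(y',t)$ is a linear coordinate system, and in it
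\[
f_i(y',t)=(y',\varphi(y',t)).
\]
Here $\varphi=t$ for $t\leq0$. For $t>0$ we have $0<\varphi\leq Ct$ and $|d^m\varphi|\leq C'_mt^{1-m}$.

Let $g(t)=te^{-1/t^2}$, with $g(0)=0$, and consider the smooth homeomorphism $G(y',t)=(y',g(t))$. For $t>0$, each derivative of $g\circ\varphi$ is a finite sum of terms $g^{(k)}(\varphi)$ multiplied by products of derivatives of $\varphi$. Since $g$ is flat at $0$, each such term is $O(t^N)$ for every $N$ as $t\to0$. For $t\leq0$ we have $g\circ\varphi=g(t)$. Therefore $g\circ\varphi$ is smooth on $\R^n$. So $Gf_i$ is a smooth homeomorphism, and $f_i=G^{-1}(Gf_i)$ is factorable.
\end{proof}

A smooth path $f^s$, $s\in[0,1]$, of diffeomorphisms of $U$ is a \emph{bounded isotopy} if the $f^s$ form a bounded family and
\begin{equation}\label{speed}
|\partial_sf^s|\leq Ct,\qquad|\partial_s\,df^s|\leq C .
\end{equation}
Products and inverses of bounded isotopies are bounded isotopies, by the chain rule and the cases $m\leq2$ of \eqref{bounded}.

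\begin{lemma}\label{isotopy}
If $f^s$ is a bounded isotopy with $f^0=\id$, then $f^1$ is factorable.
\end{lemma}

\begin{proof}
The map $f^{s'}(f^s)^{-1}$ is bounded, and its differential is within $C'|s'-s|$ of $I$. Subdivide $[0,1]$ finely and apply Lemma \ref{flatten} to each step.
\end{proof}

Next we define the strands. For a smooth function $\gamma:(0,\infty)\to\R$, put
\[
S_\gamma(z,u,t)=(z,u+\gamma(t),t),\qquad H[\gamma]=S_\gamma HS_\gamma^{-1}.
\]
We only use functions with $|\gamma'|\leq2$ and $|\gamma^{(m)}|\leq c_mt^{1-m}$ for $m\geq2$, where the $c_m$ are fixed. For these, the hypotheses on $H$ give the following facts.
\begin{itemize}
\item[(a)] $H[\gamma]$ is the identity outside $\{|u-\gamma(t)|\leq\eps t\}$.
\item[(b)] $H[\gamma]^{\pm1}$ changes $t$ and $z$ by at most $\eps t$, and changes $u$ by at most $3\eps t$.
\item[(c)] The value of $H[\gamma]^{\pm1}$ at a point of height $t$ depends only on the restriction of $\gamma$ to $[(1-\eps)t,(1+\eps)t]$.
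\item[(d)] The maps $H[\gamma]$ form a bounded family.
\end{itemize}
Fact (d) follows from (b) and the chain rule, since $S_\gamma$ preserves heights.

Put $A=H\circ H[1]^{-1}$, where $1$ is the constant function, and put $a_j=4^{-j}$. The next lemma cuts $A$ off at height about $a_j$ and moves the cut down by one level.

\begin{lemma}\label{caps}
For each $j\geq0$ there is a bounded isotopy $P_j^s$, with constants independent of $j$, that has the following properties. We write $P_j=P_j^0$.
\begin{enumerate}
\item $P_j^1=P_{j+1}$.
\item $P_j^s=\id$ on $\{t\leq0.24\,a_j\}$, and $P_j=\id$ on $\{t\leq0.96\,a_j\}$.
\item $P_j^s=A$ on $\{t\geq2.05\,a_j\}$.
\item $P_j^s$ and its inverse change heights by less than one percent.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,1]$, $\chi=1$ on $[2,\infty)$ and $0\leq\chi'\leq2$. Write $a=a_j$ and $m=4/a$. For $0\leq i<m$, write $i=4q+r$ with $0\leq r\leq3$, and define functions of $t$ by
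\[
(\alpha_{2i},\alpha_{2i+1})=
\begin{cases}
\bigl(qa,\ qa+a\chi(t/a)\bigr)&\text{if } r=0,\\
\bigl((q+1)a,\ (q+1)a\bigr)&\text{if } r\neq0,
\end{cases}
\]
\[
(\beta_{2i},\beta_{2i+1})=\Bigl(\frac{ia}4,\ \frac{ia}4+\frac a4\,\chi(4t/a)\Bigr).
\]
Let $\gamma_l=(1-s)\alpha_l+s\beta_l$ for $0\leq l<2m$, and set
\begin{equation}\label{word}
P_j^s=H[\gamma_0]\,H[\gamma_1]^{-1}H[\gamma_2]\,H[\gamma_3]^{-1}\cdots H[\gamma_{2m-2}]\,H[\gamma_{2m-1}]^{-1}.
\end{equation}
For $s=0$ the pairs with $r\neq0$ cancel, so that
\[
P_j=\prod_{q=0}^{1/a-1}H[qa]\,H[qa+a\chi(t/a)]^{-1},
\]
with $q$ increasing from left to right. For $s=1$, the word \eqref{word} is this same product with $a/4$ in place of $a$. This proves (1).

We have $\gamma_{2i}=\gamma_{2i+1}$ for $t\leq a/4$, and for $t\leq a$ when $s=0$. By (b) and (c), each pair $H[\gamma_{2i}]H[\gamma_{2i+1}]^{-1}$ is then the identity on the corresponding region in (2). This proves (2).

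For $t\geq2a$ we have $\gamma_0=0$, $\gamma_{2m-1}=1$ and $\gamma_{2i-1}=\gamma_{2i}$. Grouping \eqref{word} into its first letter, the pairs $H[\gamma_{2i-1}]^{-1}H[\gamma_{2i}]$, and its last letter gives (3) in the same way.

It remains to obtain estimates that do not depend on the length of the word. Both $\gamma_l(t)$ and $la/8$ lie in $[qa,(q+1)a]$, where $q=\lfloor l/8\rfloor$. Hence
\begin{equation}\label{position}
|\gamma_l(t)-la/8|\leq a .
\end{equation}
Start with a point $(z_0,u_0,t_0)$ with $t_0\leq4a$, and apply the letters of \eqref{word} one at a time. Say that the $l$-th letter \emph{acts} if, when its turn comes, the current point lies in the closed set $\{|u-\gamma_l(t)|\leq\eps t\}$. By (a), a letter that does not act is the identity near the current point, and this remains true for nearby values of $s$.

We claim that at most $32$ letters act. If not, consider the first $33$ that do. By (b), during these steps the height stays below $5a$, and $u$ changes by at most $33\cdot15\,\eps a<a/10$ in total. By \eqref{position}, the index $l$ of each of these letters satisfies $|u_0-la/8|<2a$. At most $32$ integers satisfy this inequality, which proves the claim. The same argument applies to the inverse word.

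Thus, near any point of height at most $4a$, the maps $P_j^s$ and $(P_j^s)^{-1}$ are compositions of at most $32$ letters. At larger heights they equal $A$ and $A^{-1}$, by (3). Now (4) follows from (b), and the uniform bounds \eqref{bounded} follow from (d).

By (2) and (3), $P_j^s$ depends on $s$ only at heights between $0.24\,a$ and $2.05\,a$. On the range $a/5\leq t\leq5a$ we have $|\partial_s\gamma_l|\leq a\leq5t$ and $|\partial_s\gamma_l'|\leq2$. So the shears $S_{\gamma_l}^{\pm1}$, and hence the letters, satisfy \eqref{speed} there with uniform constants. The same then holds for $P_j^s$.
\end{proof}

We can now finish the proof of Theorem \ref{wedge}. Define
\[
Q_j^s=P_j^s\,P_j^{-1}\quad(j\text{ even}),\qquad Q_j^s=P_j^{-1}P_j^s\quad(j\text{ odd}).
\]
These are bounded isotopies with uniform constants, and $Q_j^0=\id$. By Lemma \ref{caps}, $Q_j^s$ is the identity outside the slab $\{0.24\,a_j\leq t\leq2.1\,a_j\}$. Slabs with indices of the same parity are disjoint. Hence
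\[
Q_+^s=\prod_{j\text{ even}}Q_j^s\qquad\text{and}\qquad Q_-^s=\prod_{j\text{ odd}}Q_j^s
\]
are bounded isotopies starting at the identity. By Lemma \ref{isotopy}, $Q_+^1Q_-^1$ is factorable.

Let $p$ have height $0<t\leq0.7$, and choose $j\geq1$ with $0.7\,a_j\leq t\leq2.8\,a_j$. By (4) of Lemma \ref{caps}, applying up to four maps $P_i^{\pm1}$ keeps $p$ in the region $\{0.6\,a_j<t<3a_j\}$. On this region $P_{j-1}=\id$ and $P_{j+1}=A$, and $Q_i^1=\id$ unless $i\in\{j-1,j\}$. Therefore
\[
Q_+^1Q_-^1(p)=
\begin{cases}
P_{j+1}P_j^{-1}P_{j-1}^{-1}P_j(p)=A(p)&\text{if } j\text{ is even},\\
P_jP_{j-1}^{-1}P_j^{-1}P_{j+1}(p)=A(p)&\text{if } j\text{ is odd}.
\end{cases}
\]
So $Q_+^1Q_-^1=A$ on $\{t\leq0.7\}$. On $\{|u|<\frac12,\ t<0.7\}$ the map $H[1]$ is the identity, and hence $A=H$ there. \qed

\section{Proofs of the main results}\label{proofs}

\subsection{A model along a torus}

Write the points of $\R^5$ as $(x,y)$, with $x\in\R^2$ and $y=(v,u,t)\in\R^3$. Let $\rho$ be either the identity of $\R^3$ or the reflection $v\mapsto-v$. Let $m\in\Z^2$ act by $(x,y)\mapsto(x+m,\rho^{m_1}y)$. The quotient $W$ is a flat $\R^3$-bundle over $T^2$, with its standard smooth structure. For a $\rho$-invariant set $B\subset\R^3$, let $W_B$ be the image of $\R^2\times B$ in $W$. If $B$ is a convex body, then the group $H^3(W,W\setminus\operatorname{int}W_B)\cong\Z/2$ is generated by the Thom class.

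\begin{proposition}\label{model}
There is a smooth structure $\Theta$ on $W$ such that
\begin{enumerate}
\item $\Theta$ is standard outside a compact set, and its relative class is the Thom class;
\item the identity map from $(W,\Theta)$ to the standard $W$ is an $\Sm$-isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $3$ is odd, the dilation $\Delta(p)=3p$ of $\R^5$ induces a covering $W\to W$, which preserves the Thom class. Let $K\subset\R^3$ be the closed ball of radius $\eps/20$ about $(0,0,1)$. Let $N$ be the closed $\eps/10$-neighborhood of the segment from $(0,0,\frac13)$ to $(0,0,1)$. Then $K$ and $K/3$ lie in the interior of $N$, and
\begin{equation}\label{N}
\tfrac14\leq t\leq2,\qquad|u|\leq\eps t,\qquad|v|\leq\eps t\qquad\text{on }N .
\end{equation}

By (2) of Theorem \ref{KS}, there is a smooth structure $\sigma$ on $W$ that is standard outside $W_K$ and whose relative class is the Thom class. The structure $\Delta^*\sigma$ is standard outside $W_{K/3}$, and it has the same class as $\sigma$ in $H^3(W,W\setminus\operatorname{int}W_N)$. By (3) of Theorem \ref{KS}, there is an isotopy $f^s$, supported in $W_N$ and moving points by less than $\delta=\eps/100$, from the identity to a diffeomorphism
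\[
f:(W,\sigma)\longrightarrow(W,\Delta^*\sigma).
\]

Lift $\sigma$ and the isotopy to $\R^5$, keeping the notation. For $j\in\Z$ put $\sigma_j=(\Delta^j)^*\sigma$ and $f_j=\Delta^{-j}f\Delta^j$. Then:
\begin{itemize}
\item $\sigma_j$ is standard outside $\R^2\times3^{-j}K$;
\item $f_j:(\R^5,\sigma_j)\to(\R^5,\sigma_{j+1})$ is a diffeomorphism;
\item $f_j$ is supported in $\R^2\times3^{-j}N$, and it moves a point of height $t>0$ by at most $4\delta t$.
\end{itemize}
Consider the infinite compositions
\[
H=\cdots f_1f_0f_{-1}\cdots,\qquad h=\cdots f_2f_1f_0 .
\]
By \eqref{N}, a point of height $t$ lies in the support of $f_j$ only if $\frac14\leq3^jt\leq2$. As long as the height of a moving point stays within one percent of its initial value, at most two indices $j$ can satisfy this condition. Two factors change the height by far less than one percent. Hence, near each point of $U$, at most two factors of $H$ or $h$ act. The same holds for the reversed products of the inverses.

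It follows that $H$ and $h$ are homeomorphisms of $U$, and that they and their inverses move points by at most $\eps t$. Extend them by the identity to $\R^5$. Both are the identity outside the cone $\{|u|,|v|\leq\eps t\}$.

Near a given $p\in U$ we have $H=f_b\cdots f_a$ for all $a\ll0\ll b$, and this composition is a diffeomorphism from $\sigma_a$ to $\sigma_{b+1}$. For such $a$ and $b$, the structure $\sigma_a$ is standard near $p$, and $\sigma_{b+1}$ is standard near $H(p)$. So $H$ is a diffeomorphism of $U$ for the \emph{standard} structure.

On the slab $\{1\leq t\leq3\}$, only $f_{-2}$, $f_{-1}$ and $f_0$ contribute to $H^{\pm1}$, and these maps commute with the translations of $x$ by $18\Z^2$. Moreover $H$ is the identity there for large $|(v,u)|$. By compactness, all derivatives of $H^{\pm1}$ are bounded on the slab. Since $H$ commutes with $\Delta$, the estimates \eqref{bounded} follow. Theorem \ref{wedge}, with $z=(x,v)$, now gives $H\in\Sm_5$.

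For $j\geq0$ the map $f_j$ commutes with the action of $\Z^2$. So $h$ descends to a compactly supported homeomorphism of $W$. Replacing $f$ by $f^s$ in the definition of $h$ gives a compactly supported isotopy from the identity to $h$.

Outside the zero section, $h$ is a local diffeomorphism from $\sigma=\sigma_0$ to the standard structure, by the argument used for $H$. Near the zero section, $\sigma$ is standard and $h$ lifts to $H$. Thus $h$ is an $\Sm$-isomorphism from $(W,\sigma)$ to the standard $W$. The structure $\Theta=h_*\sigma$ therefore satisfies (2). It satisfies (1) because it is isotopic to $\sigma$ with compact support.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first prove (2). Choose disjoint tubular neighborhoods of the tori, and identify each with $W$ for $\rho=\id$. Replace the smooth structure of $M$ on each of them by the structure $\Theta$ of Proposition \ref{model}. This gives a smooth structure $\Theta'$ on $M$ with $\kappa(\Theta')=\kappa(f)$, and the identity $(M,\Theta')\to M$ is an $\Sm$-isomorphism. By (3) of Theorem \ref{KS}, $f$ is isotopic to a diffeomorphism $M'\to(M,\Theta')$. As a map $M'\to M$, this is an $\Sm$-isomorphism.

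When $M=T^5$, the group $H_2(M)$ is generated by the coordinate $2$-tori. Any two of them keep some common coordinate constant, so they can all be made disjoint by translations. Hence the hypothesis of (2) holds.

To prove (1), let $M$ be a closed connected topological $5$-manifold. The interior of the union of the $0$- and $1$-handles of a handle decomposition has the homotopy type of a connected graph. It is therefore smoothable, and its first homology surjects onto $H_1(M)$. In it we choose a smoothly embedded circle $C$ that is Poincar\'e dual to $\ks(M)$ in $M$. Then $\ks(M\setminus C)=0$, so $M\setminus C$ has a smooth structure $\Theta_1$.

Let $E$ be an open tubular neighborhood of $C$, with its smooth structure $\Theta_0$. It is the mapping torus of the linear map $\rho\times\id$ of $\R^3\times\R$, for one of the two choices of $\rho$. Polar coordinates and stereographic projection give
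\[
E\setminus C=(\R\times\R\times S^3)/\Z\ \supset\ (\R^2\times\R^3)/\Z .
\]
The open set on the right is a covering space of $W$. Pull $\Theta$ back to it, and extend the result by $\Theta_0$ to a smooth structure $\Theta'$ on $E\setminus C$. The identity from $\Theta'$ to $\Theta_0$ is an $\Sm$-isomorphism. The class of $\Theta'$ relative to $\Theta_0$ is nonzero on the fibre $S^3$, so it generates $H^3(E\setminus C)\cong\Z/2$.

Consequently one of the two structures $\Theta_0,\Theta'$ has the same class on $E\setminus C$ as $\Theta_1$. Call it $\Theta''$. By (3) of Theorem \ref{KS}, there is a diffeomorphism
\[
k:(E\setminus C,\Theta'')\longrightarrow(E\setminus C,\Theta_1)
\]
that moves each point by less than half its distance to $C$. It extends by the identity on $C$ to a homeomorphism $k$ of $E$.

The smooth manifolds $(M\setminus C,\Theta_1)$ and $(E,k_*\Theta_0)$ cover $M$. On their intersection, the identity from $k_*\Theta_0$ to $\Theta_1=k_*\Theta''$ is an $\Sm$-isomorphism. Their charts together therefore define an $\Sm$-structure on $M$. \qed

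\subsection{Proof of Corollary \ref{cor}}

The product of a smooth homeomorphism with an identity map is again a smooth homeomorphism. So $\Sm$-structures and $\Sm$-isomorphisms can be multiplied by $T^{n-5}$.

For (1), take a closed $5$-manifold $M$ with $\ks(M)\neq0$. By Theorem \ref{main}, $M\times T^{n-5}$ has an $\Sm$-structure. It has no PL structure, because $\ks(M\times T^{n-5})\neq0$.

For (2), take a smooth structure on $T^5$ with nonzero class, and let $\Theta$ be its product with the standard $T^{n-5}$. Then $\kappa(\Theta)\neq0$, and $(T^n,\Theta)$ is $\Sm$-isomorphic to $T^n$ by Theorem \ref{main}. It is well known that $(T^n,\Theta)$ is not PL homeomorphic to $T^n$; we recall the argument of Kirby and Siebenmann.

Suppose that $g:(T^n,\Theta)\to T^n$ is a PL homeomorphism. After composing with a linear automorphism, we may assume that $g$ induces the identity on $\pi_1$. Let $\mu:T^n\to T^n$ be multiplication by a large odd integer. Then $g$ lifts through $\mu$ to a PL homeomorphism $(T^n,\mu^*\Theta)\to T^n$ that is as $C^0$-close to the identity as we wish. By local contractibility, this lift is isotopic to the identity. Hence $\mu^*\kappa(\Theta)=0$. This is impossible, because $\mu^*$ is the identity on cohomology with coefficients in $\Z/2$. \qed

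\begin{thebibliography}{99}

\bibitem{Al} M. M. Alexandrino, \emph{Polar foliations and isoparametric maps}, arXiv preprint, February 2011.

\bibitem{BW} J. Block and S. Weinberger, \emph{Aperiodic tilings, positive scalar curvature, and amenability of spaces}, J. Amer. Math. Soc. \textbf{5} (1992), 907--918.

\bibitem{Ce} A. V. \v Cernavski\u\i, \emph{Local contractibility of the group of homeomorphisms of a manifold}, Mat. Sb. \textbf{79} (1969), 307--356.

\bibitem{EK} R. D. Edwards and R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. \textbf{93} (1971), 63--88.

\bibitem{FQ} M. H. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton Univ. Press, 1990.

\bibitem{KSch} R. C. Kirby and M. G. Scharlemann, \emph{A curious category which equals TOP}, in: Manifolds--Tokyo 1973, Univ. Tokyo Press, 1975.

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton Univ. Press, 1977.

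\bibitem{Ma} J. N. Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology \textbf{10} (1971), 297--298.

\bibitem{SS1} M. G. Scharlemann and L. C. Siebenmann, \emph{The Hauptvermutung for smooth singular homeomorphisms}, in: Manifolds--Tokyo 1973, Univ. Tokyo Press, 1975.

\bibitem{SS2} M. G. Scharlemann and L. C. Siebenmann, \emph{The Hauptvermutung for $C^\infty$ homeomorphisms II. A proof valid for open $4$-manifolds}, Compositio Math. \textbf{29} (1974), 253--264.

\bibitem{Si} L. C. Siebenmann, \emph{Topological manifolds}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), vol.~2, Gauthier-Villars, 1971, 133--163.

\bibitem{Su} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in: Geometric Topology (Athens, Georgia, 1977), Academic Press, 1979, 543--555.

\end{thebibliography}

\end{document}
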